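\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\J}{\mathscr J}
\newcommand{\A}{\mathscr A}
\newcommand{\CC}{\mathscr C}
\newcommand{\PP}{\mathscr P}
\newcommand{\diff}{\mathrm d}
\newcommand{\dA}{\mathrm dA}
\newcommand{\del}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Minimal Lagrangians, Legendrian knots and $J$-holomorphic curves}
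\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a closed, oriented, embedded Lagrangian in a compact K\"ahler--Einstein surface of negative scalar curvature, and suppose that its mean curvature form is exact. We prove that $L$ is homologous to a union of branched minimal Lagrangians whose total genus is at most that of $L$. No smallness, symmetry or stability is assumed. We also solve a Plateau problem at infinity: if a Legendrian link in the ideal boundary of the complex hyperbolic plane has an exact Lagrangian filling with vanishing Maslov class, then it bounds a minimal Lagrangian. Both results come from a continuity method for $J$-holomorphic curves in twistor space. An embedded Lagrangian lifts to a holomorphic curve for a large perturbation of the Eells--Salamon almost complex structure, and a maximum principle allows us to follow this curve, with bounded area, as the perturbation is removed.
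\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and discussion}

Let $X$ be a compact K\"ahler--Einstein surface with negative scalar curvature and let $L\subset X$ be a closed, oriented, embedded Lagrangian. If $L$ is Hamiltonian isotopic to a minimal Lagrangian, then its mean curvature form is exact. We prove a converse at the level of cycles: \emph{if the mean curvature form is exact, then $L$ is homologous to a union of branched minimal Lagrangians of no greater genus}. This is an existence statement of Thomas--Yau type, in complex dimension two and with $c_1<0$. The same proof shows that \emph{every Legendrian link at the infinity of $\CH^2$ with an exact Lagrangian filling of Maslov class zero bounds a minimal Lagrangian}.

Our starting point is Fine's paper \cite{Fine}. There, minimal surfaces in $\mathbb H^4$ are lifted to holomorphic curves in twistor space and followed as their boundary knot moves. One outcome is that every unknot at infinity bounds a minimal disc with self-linking number zero. Fine proposes extending the theory to surfaces of higher genus and to other 4-manifolds.

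Three things stand between such a theory and general existence theorems. One needs a solution from which to start, solutions can cancel in pairs, and surfaces of higher genus can degenerate. We show that, for Lagrangian surfaces in a negative K\"ahler--Einstein surface, each of these can be overcome.

The article is arranged as follows. \S\ref{twistors} introduces the almost complex structures and the initial curves. \S\ref{fredholm} shows that immersed curves always deform and that branch points can be avoided. \S\ref{infinity} controls the curves near the infinity of $\CH^2$. \S\ref{convergence} contains the area estimate and the resulting compactness theorem. The existence theorems are proved in \S\ref{existence}.

\subsection{Statement of main results}

Throughout, $(X,J,\omega)$ is a complete K\"ahler--Einstein manifold of complex dimension two with negative scalar curvature. We assume it has bounded geometry: the injectivity radius is bounded below, and the curvature and all its derivatives are bounded. This is automatic when $X$ is compact.

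A \emph{branched minimal Lagrangian} is a weakly conformal harmonic map $f$ from a Riemann surface to $X$, non-constant on each component, with $f^*\omega=0$. The \emph{mean curvature form} of a Lagrangian $L$ is $\mu_L=\omega(H,\cdot)|_L$. It is closed, and its cohomology class is unchanged by Hamiltonian isotopy.

\begin{theorem}\label{main-closed}
Let $L\subset X$ be a closed, connected, oriented, embedded Lagrangian of genus $g$. Suppose that $\mu_L$ is exact or, more generally, cohomologous to the restriction of a closed 1-form on $X$ which is bounded together with its derivatives. Then there are closed connected branched minimal Lagrangians $f_i\colon S_i\to X$ and integers $m_i\geq1$, for $i=1,\dots,k$ with $k\geq1$, such that
\[
\sum m_i\,(f_i)_*[S_i]=[L]\in H_2(X,\Z),\qquad \sum \mathrm{genus}(S_i)\leq g .
\]
\end{theorem}

Neither the hypothesis on $\mu_L$ nor embeddedness can be dropped. The plane $\CH^2$ has no closed minimal surfaces, but it contains small embedded Lagrangian tori and immersed Lagrangian spheres. Applied to $\CH^2$, the theorem says that no closed oriented embedded Lagrangian has exact mean curvature form. This recovers the Maslov zero case of Gromov's theorem on exact Lagrangians in $\C^2$ \cite{Gromov}.

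For spheres the hypothesis on $\mu_L$ is empty.

\begin{corollary}\label{spheres}
Every embedded Lagrangian sphere in $X$ is homologous to a sum of branched minimal Lagrangian spheres. If $X\subset\mathbb{CP}^3$ is a smooth surface of degree at least five, with its K\"ahler--Einstein metric, then every class in $H_2(X,\Z)$ on which $\omega$ vanishes is represented by such a sum.
\end{corollary}

When $L$ is incompressible and undistorted, no condition on $\mu_L$ is needed and the topological type is preserved.

\begin{theorem}\label{incompressible}
Let $L\subset X$ be a closed, connected, oriented, embedded Lagrangian of positive genus. Suppose that $\pi_1(L)\to\pi_1(X)$ is injective and that the lift $\widetilde L\to\widetilde X$ to universal covers is a quasi-isometric embedding. Then, for some complex structure on $L$, there is a branched minimal Lagrangian $L\to X$ which induces the same map on fundamental groups as the inclusion. If $\pi_2(X)=0$, it is homotopic to the inclusion.
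\end{theorem}

Now regard $\CH^2$ as the unit ball in $\C^2$ and let $\Lambda\subset S^3$ be a smooth oriented Legendrian link. An \emph{exact filling} of $\Lambda$ is an oriented, properly embedded, exact Lagrangian in $\C^2$ which has no closed components and agrees with the cone over $\Lambda$ outside a compact set. The genus of a disconnected surface means the sum of the genera of its components.

\begin{theorem}\label{main-plateau}
Suppose $\Lambda$ has an exact filling of genus $g$ with vanishing Maslov class. Then $\Lambda$ is the ideal boundary of a proper branched minimal Lagrangian in $\CH^2$ of genus at most $g$. Near infinity this surface is embedded, and is smoothly asymptotic to the cone over $\Lambda$ with multiplicity one.
\end{theorem}

The hypothesis depends only on the Legendrian isotopy class of $\Lambda$ \cite{Chantraine}, and the conclusion holds for every representative. For example, every Legendrian knot which bounds a Lagrangian disc bounds a branched minimal Lagrangian disc. This includes every Legendrian unknot with $\mathrm{tb}=-1$ \cite{EF}.

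We should be clear about what is not proved. The minimal Lagrangians may have self-intersections and branch points. In Theorems \ref{main-closed} and \ref{main-plateau} necks may pinch during the deformation, and we do not reopen them. We make no claim that the result is Hamiltonian isotopic to $L$, or equivalent to it in Floer theory. Nor do we show that every Lagrangian homology class in every $X$ has a minimal representative.

\subsection{Remarks on the proofs}

For a closed 1-form $\beta$ on $X$, consider Lagrangian immersions $f$ which solve
\begin{equation}\label{soliton}
\mu_f=f^*\beta .
\end{equation}
An embedded $L$ as in Theorem \ref{main-closed} solves \eqref{soliton} for some $\beta$, because functions on $L$ extend to $X$. This is the only use of embeddedness. We then deform $\beta$ to zero.

The linearisation of \eqref{soliton} reduces to a scalar operator which obeys the maximum principle, however large $\beta$ is. So immersed solutions always deform, and they cannot cancel in pairs.

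When $\beta$ is large the Gauss--Bonnet formula gives no bound on area, even if $X$ is negatively curved. However, the maximum principle also bounds the Hamiltonian which drives the deformation. This yields $|\frac{\diff}{\diff t}\mathrm{Area}|\leq C\,\mathrm{Area}$, with $C$ independent of the surface. Since the path of solutions never turns back in $t$, this inequality can be integrated.

Solutions of \eqref{soliton} lift to holomorphic curves in twistor space, so Gromov compactness describes how they degenerate. For a generic path of perturbations, every simple curve is immersed. After a degeneration we can therefore restart the deformation from the simple curves underlying the limit.

\subsection{Context: minimal Lagrangians}

Schoen and Wolfson \cite{SW} sought minimal Lagrangian surfaces by minimising area among Lagrangians. Their minimisers can have conical points, in which case they need not be minimal, and such points do occur in K3 surfaces \cite{Wolfson2}. Thomas and Yau \cite{TY} and Joyce \cite{Joyce} proposed using mean curvature flow instead. The flow forms singularities \cite{Neves}, and continuing through them is understood only in particular cases, such as the neck pinches of \cite{LSS}. For negative K\"ahler--Einstein metrics it converges when the mean curvature form is exact and suitably small \cite{HLi}.

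The closest earlier work is that of Y.-I. Lee \cite{Lee}. She uses the strict stability of minimal Lagrangians (see \cite{Oh}) to follow a \emph{given} minimal Lagrangian surface as the K\"ahler--Einstein metric varies. Minimal Lagrangian spheres are constructed near nodal degenerations in \cite{BR}, so for vanishing cycles those two papers suggest another route to Corollary \ref{spheres}. Yang Li \cite{YLi} discusses continuity methods for the Thomas--Yau conjecture in the Calabi--Yau setting. Closed minimal Lagrangians in complex hyperbolic surfaces are constructed near the Fuchsian locus in \cite{LM}. To our knowledge, the new points here are the use of \eqref{soliton} to start from an arbitrary embedded surface, and the area estimate for this non-variational equation.

Several ingredients are borrowed. The description of minimal Lagrangians in the canonical circle bundle appears in Bryant \cite{Bryant}, and \eqref{angle} below is a perturbed form of a formula of Wolfson \cite{Wolfson1}. Two ideas come from \cite{Fine}: that a branch point forces a cokernel of dimension at least two, and that barriers together with White's theorem \cite{White} give compactness at infinity.

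\section{The twistor geometry of a K\"ahler--Einstein surface}\label{twistors}

In this section we define a family of almost complex structures on twistor space. We then show that the Lagrangians in our theorems lift to holomorphic curves for a member of the family (Lemmas \ref{start-closed} and \ref{start-plateau}).

We scale the metric so that the Ricci form is $-\omega$. On a Riemann surface we write $*\eta=-\eta\circ j$ for 1-forms $\eta$. The area form of a weakly conformal map to $X$ is denoted $\dA$; it vanishes at branch points.

\subsection{The canonical circle bundle}

Let $\pi\colon N\to X$ be the circle bundle of those $(2,0)$-forms which equal $\diff z_1\wedge\diff z_2$ in some unitary frame. Write $\Omega$ for the tautological 2-form on $N$, $\del_\phi$ for the generator of the circle action, and $\alpha$ for the Levi-Civita connection form. Omitting $\pi^*$ from the notation, we have
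\begin{equation}\label{structure}
\diff\Omega=i\alpha\wedge\Omega,\qquad \diff\alpha=-\omega .
\end{equation}
The second equation is the Einstein condition. An oriented Lagrangian immersion $f$ has a unique lift $F$ to $N$ with $F^*\Omega=\dA$. The standard formula for mean curvature in terms of the Lagrangian angle reads
\begin{equation}\label{dazord}
F^*\alpha=\mu_f .
\end{equation}

\subsection{Perturbing the Eells--Salamon structure}

Put $Z=\R\times N$, with $s$ the coordinate on $\R$. The point $(s,\Omega)$ determines the self-dual form $\tanh(s)\,\omega+\sech(s)\re\Omega$, and so an orthogonal complex structure $I$ on the tangent space of $X$. This identifies $Z$ with the twistor space of $X$ minus the two sections $\pm J$.

\begin{definition}
A 1-form $\lambda$ on $N$ is \emph{admissible} if $\lambda-\alpha$ is closed and bounded with all its derivatives, and $\kappa=\lambda(\del_\phi)$ satisfies $\kappa\geq\frac12$. Such a form gives a splitting
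\[
TZ=\xi\oplus\langle\del_s,\del_\phi\rangle,\qquad \xi=\ker\diff s\cap\ker\lambda\cong\pi^*TX .
\]
We define $\J_\lambda$ to be the almost complex structure which preserves the splitting, equals $I$ on $\xi$, and satisfies $\diff s\circ\J_\lambda=\lambda$.
\end{definition}

For $\lambda=\alpha$ this is the structure of Eells and Salamon \cite{ES}. A 2-plane in $TX$ is $I$-complex precisely when it annihilates the two self-dual forms orthogonal to that of $I$. Hence a suitably oriented surface $F\colon S\to Z$, whose projection $f$ to $X$ is immersed, is $\J_\lambda$-holomorphic if and only if
\begin{equation}\label{CR}
F^*(\omega-\sinh(s)\re\Omega)=0,\qquad F^*\im\Omega=0,\qquad F^*\lambda+*\diff s=0 .
\end{equation}
Here the conformal structure is the one induced by $f$. Differentiating the last equation, and using $F^*\omega=\tanh(s)\,\dA$, gives
\begin{equation}\label{angle}
\diff*\diff s=\tanh(s)\,\dA .
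\end{equation}
So $s\equiv0$ on an immersed holomorphic curve, provided that $s$ is bounded and the curve is complete with bounded geometry.

\begin{definition}
A \emph{$\lambda$-curve} is a $\J_\lambda$-holomorphic map $F\colon S\to Z$ which is non-constant on each component and has $s\equiv0$. We always write $f$ for its projection to $X$.
\end{definition}

A $\lambda$-curve is tangent to $\xi$, so $\diff F$ and $\diff f$ have the same zeros and comparable norms. By \eqref{CR}, $f$ is weakly conformal and Lagrangian, with $F^*\Omega=\dA$. By \eqref{dazord},
\begin{equation}\label{mean-curvature}
\mu_f=F^*(\alpha-\lambda).
\end{equation}
Conversely, the lift of an oriented Lagrangian immersion satisfying \eqref{mean-curvature} is a $\lambda$-curve. In particular the mean curvature of $f$ is bounded in terms of $\lambda$ alone, and $\alpha$-curves project to branched minimal Lagrangians.

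\begin{lemma}\label{start-closed}
Let $L$ be as in Theorem \ref{main-closed}. There is a closed 1-form $\beta$ on $X$, bounded with all its derivatives, for which the lift of $L$ is an $(\alpha-\beta)$-curve.
\end{lemma}

\begin{proof}
By hypothesis $\mu_L=\beta_0|_L+\diff h$ for such a form $\beta_0$. As $L$ is embedded, $h$ extends to a compactly supported function on $X$. Take $\beta=\beta_0+\diff h$. The form $\alpha-\beta$ is admissible, with $\kappa=1$.
\end{proof}

\subsection{Curves with a Legendrian link at infinity}

We work in two settings. In the \emph{closed setting} the domain of a curve is a closed surface. In the \emph{Plateau setting} $X=\CH^2$ and a Legendrian link $\Lambda$ is fixed. We then write $r$ for the distance from the centre of the ball, and $\CC$ for the union of the geodesic rays from the centre to $\Lambda$.

\begin{lemma}\label{recentre}
Let $y_j\in\CC$ tend to infinity. After passing to a subsequence, there are holomorphic isometries $\phi_j$, sending $y_j$ to the centre, such that $\phi_j(\CC)$ converges smoothly on compact sets to a totally geodesic Lagrangian plane $\Pi$.
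\end{lemma}

\begin{proof}
Let $p_j\in\Lambda$ be the end of the ray through $y_j$. Use Heisenberg coordinates $(z,v)\in\C\times\R$ on $S^3$ with $p_j$ at the origin and $-p_j$ at infinity. Since $\Lambda$ is Legendrian, near the origin it has the form $z=c\tau+O(\tau^2)$, $v=O(\tau^3)$, uniformly in $j$. Apply the Heisenberg dilation which takes $y_j$ to the centre. The images of $\Lambda$ subconverge smoothly to a horizontal line, and the vertex of $\CC$ tends to the point at infinity. The rays of $\CC$ therefore converge to the geodesics joining that point to the line. These sweep out a totally geodesic Lagrangian plane.
\end{proof}

Thus, outside a compact set, $\CC$ has bounded geometry and a tubular neighbourhood of uniform radius. Fix $\epsilon_0>0$ small compared with these bounds.

\begin{definition}
A $\lambda$-curve $F\colon S\to Z$ \emph{fills $\Lambda$} if $S$ has no closed components and, outside a compact subset of $S$, the map $f$ is an orientation-preserving parametrisation of a normal graph over the ends of $\CC$ with $C^2$ norm less than $\epsilon_0$.
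\end{definition}

Such a curve is proper and has finite topological type. By elliptic regularity its ends have bounded geometry. In the Plateau setting, each connected curve we consider fills a sublink of $\Lambda$.

\begin{lemma}\label{start-plateau}
An exact filling of $\Lambda$ with vanishing Maslov class gives an immersed $(\alpha-\diff h)$-curve which fills $\Lambda$ and projects to $\CC$ outside a compact set. Here $h$ is a bounded function on $\CH^2$ whose covariant derivatives all tend to zero at infinity.
\end{lemma}

\begin{proof}
The map $z\mapsto z/\sqrt{1-|z|^2}$ is a symplectomorphism $\CH^2\to\C^2$, up to a constant factor, and it preserves rays. So we may regard the filling $L$ as lying in $\CH^2$.

Trivialise $N$ using $\diff z_1\wedge\diff z_2$. Then $\mu_L=\alpha_0|_L-\diff\vartheta$, where $\vartheta$ is the Lagrangian angle and $\alpha_0$ is a primitive of $-\omega$ proportional to $\im(\bar z\cdot\diff z)/(1-|z|^2)$. By hypothesis $\alpha_0|_L$ is exact and $\vartheta$ is real-valued. So $\mu_L=\diff h$ for a function $h$ on $L$.

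On $\CC$ the form $\alpha_0$ vanishes and $\vartheta$ is constant along rays. Hence $h$ is constant along rays near infinity. Since $L$ is embedded, $h$ extends to a smooth function on the closed ball. The complex hyperbolic derivatives of any such function tend to zero at the boundary.
\end{proof}

\section{Fredholm theory}\label{fredholm}

There are two main results in this section.
\begin{itemize}
\item Theorem \ref{openness}: an immersed $\lambda$-curve survives every small change of $\lambda$.
\item Theorem \ref{generic}: along a generic path of admissible forms, the simple curves are immersed.
\end{itemize}
In the Plateau setting we will quote Theorem \ref{uniform-ends}, whose proof does not depend on this section. H\"older spaces have no weights. They are defined using a smooth conformal metric on $S$ which agrees with the induced one outside a compact set.

\subsection{The linearised equations}

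Write $\alpha=\kappa^{-1}\lambda+\gamma$. The form $\gamma$ vanishes on $\del_\phi$, so it is a section of $\pi^*T^*X$. Given a $\lambda$-curve $F$ and a section $Y$ of $F^*TZ$, put
\[
\zeta=F^*(\gamma\circ J),\qquad \sigma=\diff s(Y),\qquad u=\lambda(Y),\qquad a=-\omega(Y,\diff F\,\cdot).
\]
Where $F$ is immersed, the component of $\pi_*Y$ normal to $f$ is $Ja^\sharp$, and $(\sigma,u,a)$ determines $Y$ modulo tangent vectors. At a branch point, $a$ vanishes.

\begin{proposition}\label{linearisation}
Vary $F$ in the direction $Y$, and vary $\lambda$ by a closed form $\dot\lambda$. Up to the sign of the first component, the derivative of \eqref{CR} is $D(\sigma,u,a)+(0,0,F^*\dot\lambda)$, where
\begin{equation}\label{D}
D(\sigma,u,a)=\Big(\diff a+\sigma\,\dA,\ \ \diff*a+\zeta\wedge*a+\kappa^{-1}u\,\dA,\ \ a+\diff u+*\diff\sigma\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use Cartan's formula. The first expression in \eqref{CR} has derivative $-\diff a-\sigma\,\dA$. The third has derivative $\diff u+a+*\diff\sigma+F^*\dot\lambda$, by \eqref{structure}. The variation of $*$ plays no part because $\diff s=0$.

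For the second, take unitary coordinates $x_k+iy_k$ at a point, with $f$ tangent to the $x$-plane. Then
\[
\re\Omega=\diff x_1\wedge\diff x_2-\diff y_1\wedge\diff y_2,\qquad \im\Omega=\diff x_1\wedge\diff y_2+\diff y_1\wedge\diff x_2,
\]
and so $F^*\iota_Y\im\Omega=*a$. By \eqref{structure}, $\diff\im\Omega=(\kappa^{-1}\lambda+\gamma)\wedge\re\Omega$. Contracting this with $Y$ and pulling back gives
\[
\big(\kappa^{-1}u+\gamma(Ja^\sharp)\big)\dA=\kappa^{-1}u\,\dA+\zeta\wedge*a .\qedhere
\]
\end{proof}

Define two operators from functions to 2-forms:
\[
P_0\sigma=-\diff*\diff\sigma+\sigma\,\dA,\qquad Pu=-\diff*\diff u-\zeta\wedge*\diff u+\kappa^{-1}u\,\dA .
\]
They are elliptic with smooth coefficients, even at branch points. Eliminating $a$, the equation $D(\sigma,u,a)=(p,q,\eta)$ becomes the triangular system
\begin{equation}\label{triangular}
P_0\sigma=p-\diff\eta,\qquad Pu=q-\diff*\eta-\zeta\wedge(*\eta+\diff\sigma),\qquad a=\eta-\diff u-*\diff\sigma .
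\end{equation}

\begin{lemma}\label{scalar}
In either setting, $P_0$ and $P$ are isomorphisms $C^{2,1/2}\to C^{0,1/2}$. If $u\in C^{2,1/2}$ and $|Pu|\leq c\,\kappa^{-1}\dA$, then $|u|\leq c$.
\end{lemma}

\begin{proof}
The zeroth order coefficients are non-negative and positive away from the branch points. On the ends they are bounded below. So both operators obey the maximum principle for bounded functions, in its Omori--Yau form when $S$ is non-compact. This gives injectivity and, by comparison with constants, the estimate.

On a closed surface the index is zero, which finishes the proof. Otherwise, add a large constant to a compactly supported function which is strictly superharmonic at the branch points. The result is a bounded, uniformly strict supersolution. Solving Dirichlet problems on an exhaustion with this barrier, and applying Schauder estimates, gives surjectivity.
\end{proof}

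\subsection{Deforming immersed curves}

\begin{theorem}\label{openness}
Let $F$ be an immersed $\lambda$-curve, in either setting. For each admissible $\lambda'$ sufficiently close to $\lambda$ in $C^5$, there is an immersed $\lambda'$-curve which is a $C^{2,1/2}$-small normal graph over $F$. It depends smoothly on $\lambda'$ along smooth paths.
\end{theorem}

\begin{proof}
Regard \eqref{CR} as an equation for a $C^{2,1/2}$ section of the normal bundle of $F$. Its linearisation is $D\colon C^{2,1/2}\to C^{1,1/2}$. Given $(p,q,\eta)\in C^{1,1/2}$, Lemma \ref{scalar} shows that \eqref{triangular} has a unique solution with $\sigma,u\in C^{2,1/2}$ and $a\in C^{1,1/2}$. The first two components of \eqref{D} show that $\diff a$ and $\diff*a$ lie in $C^{1,1/2}$, so $a\in C^{2,1/2}$. Thus $D$ is an isomorphism.

The implicit function theorem now gives a $\J_{\lambda'}$-holomorphic graph. It is smooth by elliptic regularity, and has $s\equiv0$ by \eqref{angle}.
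\end{proof}

If $F$ fills $\Lambda$ and its graph over $\CC$ tends to zero in $C^2$ at infinity, then the nearby curves also fill $\Lambda$. This holds for the curve of Lemma \ref{start-plateau}. By Theorem \ref{uniform-ends}, it also holds whenever $\lambda=\alpha$ outside a compact set.

\subsection{Curves with branch points}\label{branch}

Let $\beta$ be a closed 1-form on $X$, bounded with all its derivatives. In the closed setting put $U=X$. In the Plateau setting we assume that $\beta$ has compact support, and take $U$ to be an open ball containing the support.

Choose a sequence of non-zero functions $\varphi_i\in C^\infty_c(\pi^{-1}U)$ which is dense in the $C^0$ norm. Let $\PP$ be the separable Banach space of sequences $(c_i)$ with $\sum|c_i|\,\|\varphi_i\|_{C^i}<\infty$. Each sequence defines a smooth function $\psi=\sum c_i\varphi_i$ on $N$. For $\psi$ in a small ball of $\PP$, the forms
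\begin{equation}\label{path}
\lambda_t=\alpha-(1-t)\beta-t(1-t)\,\diff\psi,\qquad t\in[0,1],
\end{equation}
are admissible.

A connected curve is \emph{simple} if it has an injective point, that is, a point $z$ with $\diff F_z\neq0$ and $F^{-1}(F(z))=\{z\}$. Every closed connected curve is a branched cover of a simple one, and the injective points of a simple curve are dense \cite[\S2.5]{MS}. The proof of density applies equally to proper curves. A connected curve which fills a link is simple, since it has multiplicity one near infinity.

\begin{theorem}\label{generic}
There are arbitrarily small $\psi\in\PP$ with the following property. For all $t\in(0,1)$, every simple $\lambda_t$-curve whose projection meets $U$ is immersed.
\end{theorem}

We use a form of the Sard--Smale theorem which does not require the moduli space to be smooth.

\begin{lemma}\label{sard}
Let $\Phi$ be a smooth map from an open subset of $\mathscr X\times\PP$ to $\mathscr Y$, where $\mathscr X$ and $\mathscr Y$ are Banach spaces, and suppose its derivative along $\mathscr X$ is Fredholm. Let $\mathscr Z\subset\Phi^{-1}(0)$ be second countable. If the projection $\ker\diff\Phi_z\to\PP$ fails to be surjective for every $z\in\mathscr Z$, then $\mathscr Z$ has meagre image in $\PP$.
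\end{lemma}

\begin{proof}
It suffices to treat the points $z\in\mathscr Z$ at which $\diff\Phi_z$ has a given corank $c$. Near such a point, compose $\Phi$ with a projection of $\mathscr Y$ onto the image of $\diff\Phi_z$. The zero set of the composite is a manifold $Q$ which contains the nearby points of $\mathscr Z$, and $Q\to\PP$ is Fredholm.

At a nearby $z'\in\mathscr Z$ of corank $c$, the projection is injective on the image of $\diff\Phi_{z'}$. So $T_{z'}Q=\ker\diff\Phi_{z'}$, and $z'$ is a critical point of $Q\to\PP$. The critical values are meagre, by the Sard--Smale theorem, and countably many such neighbourhoods suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Consider the set of triples $(F,t,\psi)$ where $F$ is a simple $\lambda_t$-curve which meets $\pi^{-1}U$ and has a branch point. With the topology of smooth convergence on compact sets, this set is second countable. By Theorem \ref{uniform-ends}, convergence in this topology is automatically uniform on the ends. So it is enough to apply Lemma \ref{sard} near one such triple.

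\medskip\noindent\textbf{Step 1: a Fredholm equation.}
In the closed setting, let $\Phi$ be the usual Cauchy--Riemann operator. Its variables are the map, a complex structure in a finite-dimensional family which covers a neighbourhood in Teichm\"uller space, and the parameters $t$ and $\psi$.

In the Plateau setting we treat the ends as graphs. Choose a compact subsurface $S_0\subset S$ which contains the branch points in its interior, and whose complement consists of embedded collars. Split $F^*TZ=E\oplus E^\perp$, where $E$ is the complex line bundle containing the image of $\diff F$. Modify the metric of $Z$ near $F(\del S_0)$ so that a totally geodesic hypersurface meets the curve orthogonally along $F(\del S_0)$.

We use maps $\exp Y$, where $Y$ is continuous and is $C^{2,1/2}$ on each side of $\del S_0$. The $E$-component of $Y$ is required to be tangent to $\del S_0$ along that curve. Outside $S_0$ it is required to be a fixed, compactly supported, linear extension of its values on $\del S_0$. On $S_0$ we impose the Cauchy--Riemann equation, with the complex structure again in a finite-dimensional family. Outside $S_0$ we impose \eqref{CR}. Every nearby curve arises in this way: cut it along the hypersurface, parametrise the compact piece conformally, and write the rest as a graph.

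The linearisation is block triangular. One block is $\bar\del$ on $E|_{S_0}$ with a totally real boundary condition, which is Fredholm. The other is a Cauchy--Riemann operator on $E^\perp$ over all of $S$, equal to $D$ on the ends. By Theorem \ref{uniform-ends}, its coefficients approach those of the operator $D$ for the curve of Lemma \ref{start-plateau}, which is invertible. Patch that inverse with an interior parametrix, noting that the Cauchy transform sends piecewise $C^{1,1/2}$ functions to continuous, piecewise $C^{2,1/2}$ functions. This shows that the second block is Fredholm too.

\medskip\noindent\textbf{Step 2: a branch point imposes two conditions.}
Take an element of $\ker\diff\Phi$, with components $Y$, $\dot t$ and $\dot\psi$. Let $\dot\lambda$ be the resulting variation of $\lambda_t$, and put $\eta=-F^*\dot\lambda$. Proposition \ref{linearisation} gives $D(\sigma,u,a)=(0,0,\eta)$ where $F$ is immersed, and hence everywhere. Since $\eta$ is closed, \eqref{triangular} and Lemma \ref{scalar} give
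\begin{equation}\label{velocity}
\sigma=0,\qquad Pu=-\diff*\eta-\zeta\wedge*\eta,\qquad a=\eta-\diff u .
\end{equation}
So $u$ is determined linearly by $(\dot t,\dot\psi)$.

At a branch point $p$, both $a$ and $\eta$ vanish. Therefore $\diff u_p=0$. We write this condition as
\[
\dot t\,b+\ell(\dot\psi)=0,\qquad b\in T_p^*S,\quad \ell\colon\PP\to T_p^*S .
\]
If $\ell$ is surjective, then $\dot\psi$ is confined to the proper subspace $\ell^{-1}(\R b)$, and Lemma \ref{sard} finishes the proof.

\medskip\noindent\textbf{Step 3: the conditions are independent.}
When $\dot\lambda=\diff\varphi$, put $v=u+\varphi\circ F$. Then \eqref{velocity} becomes $Pv=\kappa^{-1}(\varphi\circ F)\,\dA$, and $\diff u_p=\diff v_p$.

Suppose $\ell$ is not surjective. Then there is a non-zero $e\in T_pS$ with $\diff v(e)=0$ for all $\varphi\in\PP$. By density and elliptic estimates, the same holds for all $\varphi\in C^\infty_c(\pi^{-1}U)$.

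Let $G$ be the distribution on $S$ given by $q\mapsto\diff(P^{-1}q)(e)$. The distribution $P^*G$ is supported at $p$ and has order exactly one. Near an injective point lying over $U$, the function $\varphi\circ F$ can be chosen freely, so $G$ vanishes there. By unique continuation, $G$ is supported at $p$. But then $P^*G$ either vanishes or has order at least two. This contradiction shows that $\ell$ is surjective.
\end{proof}

\section{Convergence of minimal Lagrangians near infinity}\label{infinity}

This section concerns only the Plateau setting. Its purpose is to prove the following.

\begin{theorem}\label{uniform-ends}
Fix a ball $U\subset\CH^2$, an integer $k\geq2$ and $\epsilon>0$. There is a radius $R$ with the following property. If $\lambda=\alpha$ outside $\pi^{-1}U$ and $F$ is a $\lambda$-curve filling $\Lambda$, then the part of $f$ lying in $r\geq R$ is a single normal graph over $\CC$, with $C^k$ norm less than $\epsilon$.
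\end{theorem}

\subsection{Barriers}

\begin{lemma}\label{limit-in-plane}
Let $M_j$ be proper branched surfaces which are minimal outside $U$ and lie within a fixed distance of $\CC$. With $\phi_j$ and $\Pi$ as in Lemma \ref{recentre}, every Hausdorff limit $M$ of the sets $\phi_j(M_j)$ is contained in $\Pi$.
\end{lemma}

\begin{proof}
The function $\rho=\dist(\cdot,\Pi)$ is bounded on $M$. The sectional curvature is at most $-c^2$ for some $c>0$, so off $\Pi$ the trace of $\Hess\rho$ on any 2-plane is at least $c\tanh(c\rho)$.

Suppose $\rho(x)>0$ for some $x\in M$. For small $\delta>0$, the function $\rho-\delta\sqrt{1+r^2}$ attains its maximum over $M$ at a point where $\rho\geq\rho(x)/2$. There its Hessian has positive trace on every 2-plane. Subtracting the fourth power of the distance from that point makes the maximum strict. The modified function then has a nearby local maximum on $\phi_j(M_j)$ for large $j$. This is impossible, because it is strictly subharmonic on minimal surfaces there, and $\phi_j(U)$ leaves every compact set.
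\end{proof}

\begin{lemma}\label{hull}
For each curve in Theorem \ref{uniform-ends}, the graph over $\CC$ tends to zero at infinity, with all its derivatives. Moreover, the images $f(S)$ all lie within a fixed distance of $\CC$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{limit-in-plane} with $M_j=f(S)$ for all $j$. This shows that the graph tends to zero in $C^0$. Elliptic regularity gives the same for its derivatives.

Let $K$ be the closed convex hull of $\CC\cup U$. The set $\CC\cup U$ is quasiconvex, so $K$ lies within a bounded distance of $\CC$ \cite[Proposition 2.5.4]{Bowditch}. The function $\dist(f,K)$ is subharmonic where it is positive, and tends to zero at infinity. It therefore vanishes.
\end{proof}

\subsection{The proof of Theorem \ref{uniform-ends}}

We use the following result of White \cite{White}, in the way it is used in \cite{Fine}. Suppose a sequence of proper stationary integral 2-varifolds converges as sets to a subset of a connected, properly embedded surface. If the convergence has multiplicity one somewhere, then it is smooth with multiplicity one everywhere.

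\begin{proof}[Proof of Theorem \ref{uniform-ends}]
By Lemmas \ref{limit-in-plane} and \ref{hull}, outside a fixed compact set all the images $f(S)$ lie in the tubular neighbourhood of $\CC$. Call $y\in\CC$ \emph{good} for $f$ if the part of $f$ lying over the unit disc about $y$ is a single graph, with $C^k$ norm less than $\epsilon$. For each $f$, all sufficiently distant points are good, by Lemma \ref{hull}.

If the theorem fails, there are curves $f_j$ with bad points $y_j$ tending to infinity. Choose $y_j$ so that $r(y_j)$ is within $1$ of its supremum over the bad points of $f_j$. The point $y_j'$, lying at distance $2$ further along the same ray, is then good.

Apply the isometries $\phi_j$ of Lemma \ref{recentre}. A subsequence of the surfaces converges as sets to a subset of $\Pi$, and has multiplicity one near the limit of $\phi_j(y_j')$. By White's theorem the convergence is smooth with multiplicity one everywhere. So $y_j$ is good for large $j$, a contradiction.
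\end{proof}

\section{Convergence of $J$-holomorphic curves}\label{convergence}

Fix a path $\lambda_t$ as in \eqref{path}. In this section we bound the area along a deformation (Theorem \ref{area}) and describe the possible limits (Theorem \ref{compactness}).

We measure area with a smooth weight $w>0$ on $X$ for which $|\diff\log w|$ is bounded:
\[
\A(F)=\int_S (w\circ f)\,\dA .
\]
In the closed setting we take $w\geq1$ and proper; when $X$ is comp, $w=1$ will do. In the Plateau setting we take $w=1-|z|^2$. This is integrable over $\CC$, and hence over any curve which fills $\Lambda$.

\subsection{The area estimate}

\begin{theorem}\label{area}
There is a constant $C$, depending only on $w$ and the path $\lambda_t$, such that every family $F_t$ of immersed $\lambda_t$-curves given by Theorem \ref{openness} satisfies
\[
\Big|\frac{\diff}{\diff t}\A(F_t)\Big|\leq C\,\A(F_t).
\]
\end{theorem}

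\begin{proof}
Constants in this proof are independent of the curve. The velocity of the family is bounded and satisfies \eqref{velocity}, with $\eta=-F^*\dot\lambda$. The forms $\eta$ and $\zeta$ are pulled back from bounded forms on $N$, so they are uniformly bounded in the induced metric.

As $F$ is holomorphic, $*\eta=F^*(\dot\lambda\circ\J_\lambda)$. Hence $\diff*\eta$ is also the pull-back of a bounded form, and $|\diff*\eta|\leq C\,\dA$. Lemma \ref{scalar} now gives
\[
|u|\leq C .
\]
Next we use $a=\eta-\diff u$ and integrate by parts:
\[
\int w|a|^2\,\dA=\int w\,\eta\wedge*a+\int u\,\big(\diff w\wedge*a+w\,\diff*a\big).
\]
There is no contribution from the ends, since $w$ is integrable and $u$ and $a$ are bounded. By \eqref{D}, $\diff*a=-\zeta\wedge*a-\kappa^{-1}u\,\dA$. So the right-hand side is at most $C\int w(1+|a|)\,\dA$. It follows that $\int w|a|^2\,\dA\leq C\A$, and then $\int w|a|\,\dA\leq C\A$ by Cauchy--Schwarz.

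Finally, the first variation formula gives
\[
\frac{\diff}{\diff t}\A=\int\langle\nabla w-wH,\,Ja^\sharp\rangle\,\dA ,
\]
and $|H|\leq C$ by \eqref{mean-curvature}.
\end{proof}

\subsection{Limits of curves}

We will use Gromov compactness in the following form. Consider closed holomorphic curves in a fixed compact set, for smoothly converging almost complex structures. If their area and genus are bounded, a subsequence converges to a nodal curve with no loss of area \cite{Hummel}. No taming symplectic form is needed. For proper curves with bounded genus and locally bounded area, the same holds over a suitable compact region of the target \cite{Fish}.

\begin{theorem}\label{compactness}
Let $t_j\to t$, and let $F_j$ be $\lambda_{t_j}$-curves of genus at most $g$ with $\A(F_j)$ bounded.
\begin{enumerate}
\item Suppose the $F_j$ are closed and connected. Then a subsequence Gromov converges to a nodal curve. It has at least one non-constant component, and these components are $\lambda_t$-curves of total genus at most $g$. The value of $\A$ and the homology class pass to the limit.
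\item Suppose the $F_j$ fill $\Lambda$. Then there is a $\lambda_t$-curve $F$ which fills $\Lambda$, has genus at most $g$, and satisfies $\A(F)\leq\liminf\A(F_j)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The mean curvature of $f_j$ is uniformly bounded. By the monotonicity formula there is therefore a constant $\hbar>0$ such that $f_j$ has area at least $\hbar$ in the unit ball about each point of its image.

In the closed setting, $w$ is proper and $|\diff\log w|$ is bounded, so the bound on $\A$ confines the curves to a compact set. Their areas in $Z$ are comparable to their areas in $X$, since they are tangent to $\xi$. Gromov compactness now applies. The limit lies in $s=0$ and its projection has area at least $\hbar$. This proves the first part.

In the Plateau setting, pass to a subsequence along which $\A(F_j)$ tends to its lower limit. By Theorem \ref{uniform-ends} we may also assume that the curves converge smoothly outside a fixed ball, to a graph with small $C^2$ norm. On a larger ball their area is bounded, and Gromov compactness applies there. Normalise the limit and discard its closed components. What remains is the required curve $F$.
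\end{proof}

\section{Existence of minimal Lagrangians}\label{existence}

We now assemble the preceding results. In each proof $\lambda_t$ is the path \eqref{path}, with $\psi$ chosen as in Theorem \ref{generic}, and $C$ is the constant of Theorem \ref{area}.

\subsection{Closed surfaces}

\begin{proof}[Proof of Theorem \ref{main-closed}]
Take $\beta$ from Lemma \ref{start-closed}, so that $L$ lifts to an immersed $\lambda_0$-curve $F_0$.

By a \emph{$\lambda$-cycle} we mean a non-empty finite sum $\sum m_iF_i$ of closed connected $\lambda$-curves, with integers $m_i\geq1$. Its genus is $\sum\mathrm{genus}(F_i)$. Its weighted area $\A$ and its class in $H_2(X,\Z)$ are counted with the multiplicities $m_i$. Replacing a multiple cover by the underlying simple curve, with the appropriate multiplicity, preserves $\A$ and the class and does not increase the genus.

Let $\mathscr T$ be the set of $t\in[0,1]$ for which there is a $\lambda_t$-cycle in the class $[L]$, of genus at most $g$, with
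\begin{equation}\label{gronwall}
\A\leq e^{Ct}\A(F_0).
\end{equation}
By Theorems \ref{openness} and \ref{area}, applied to $F_0$, the set $\mathscr T$ contains a neighbourhood of $0$.

We claim that $\mathscr T$ is closed. Each closed curve has $\A\geq\hbar$, so \eqref{gronwall} bounds $\sum m_i$. Given a sequence of cycles, we may therefore assume that the number of terms, their multiplicities and their genera are constant. The first part of Theorem \ref{compactness}, applied to each term, then gives a limiting cycle with the required properties.

Let $T>0$ be the largest element of $\mathscr T$, and suppose $T<1$. Choose a corresponding cycle whose terms are simple. By Theorem \ref{generic} every term is immersed. By Theorem \ref{openness} every term continues to slightly larger values of $t$, and by Theorem \ref{area} the inequality \eqref{gronwall} is preserved. This contradicts the choice of $T$.

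So $1\in\mathscr T$. As $\lambda_1=\alpha$, the terms of the resulting cycle project to branched minimal Lagrangians.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
The first statement is the case $g=0$ of Theorem \ref{main-closed}.

For a smooth surface $X\subset\mathbb{CP}^3$ of degree at least five, $\omega$ is cohomologous to a positive multiple of the Fubini--Study form. So the classes on which it vanishes form the kernel of $H_2(X,\Z)\to H_2(\mathbb{CP}^3,\Z)$. By Lefschetz theory, this kernel is generated by vanishing cycles \cite{Lamotke}. These are embedded Lagrangian spheres for the Fubini--Study form. By Moser's theorem they are isotopic to embedded Lagrangian spheres for $\omega$. Apply the first statement to each of them, reversing orientations where necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incompressible}]
Let $\Gamma=\pi_1(L)$ and replace $X$ by $\widetilde X/\Gamma$. This cover has bounded geometry, and $L$ lifts to an embedded Lagrangian in it.

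The class $[\mu_L]$ is a homomorphism $c\colon\Gamma\to\R$. Fix $o\in\widetilde X$. By the quasi-isometry hypothesis there is a constant $K$ with $|c(\nu)|\leq K\dist(o,\nu o)$ for all $\nu\in\Gamma$. The function
\[
h(x)=\inf_{\nu\in\Gamma}\big(c(\nu)+K\dist(x,\nu o)\big)
\]
is therefore finite and Lipschitz, and satisfies $h(\nu x)=h(x)+c(\nu)$. Smooth it by averaging against an isometry-invariant kernel supported near the diagonal. Its differential then descends to a closed 1-form on $X$, bounded with all its derivatives, which restricts to the class $[\mu_L]$. So Lemma \ref{start-closed} applies.

Now repeat the proof of Theorem \ref{main-closed}. This time let $\mathscr T$ be the set of $t$ for which there is a single connected $\lambda_t$-curve, of the same genus as $L$, which satisfies \eqref{gronwall} and whose projection induces an isomorphism on fundamental groups. Two points need checking.

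First, $\mathscr T$ is closed. A loop which collapses in a Gromov limit is null-homotopic in $X$, and so also in the domain. The limit thus consists of one component of full genus, which still induces an isomorphism on $\pi_1$, together with trees of spheres. We discard the spheres.

Second, such a curve $S$ is simple. If it covers a simple curve $S'$, then $S'$ has no greater genus and the composite $H_1(S)\to H_1(S')\to H_1(X)$ is an isomorphism. So $H_1(S)\to H_1(S')$ is an isomorphism. As the genus is positive, the covering has degree one.

We conclude as before that $1\in\mathscr T$. By the Dehn--Nielsen theorem, the domain of the resulting minimal Lagrangian can be identified with $L$ so that it induces the identity on $\Gamma$, up to conjugation. Project it to the original manifold. When $\pi_2(X)=0$, the homotopy class of a map from a closed surface is determined by the induced map on $\pi_1$.
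\end{proof}

\subsection{Legendrian links}

\begin{proof}[Proof of Theorem \ref{main-plateau}]
Lemma \ref{start-plateau} gives an immersed $(\alpha-\diff h)$-curve of genus $g$ which fills $\Lambda$. We first arrange for the perturbation to have compact support.

Let $\chi$ be a smooth cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\beta=\diff(\chi(r/R)h)$. The function $h$ is bounded and its derivatives decay, so $\beta\to\diff h$ in every $C^k$ norm as $R\to\infty$. For large $R$, Theorem \ref{openness} gives an immersed $(\alpha-\beta)$-curve $F_0$ of genus $g$ which fills $\Lambda$. Fix such an $R$, and choose $U$ and $\psi$ as in \S\ref{branch}.

Let $\mathscr T$ be the set of $t\in[0,1]$ for which there is a $\lambda_t$-curve which fills $\Lambda$, has genus at most $g$ and satisfies \eqref{gronwall}. This set contains a neighbourhood of $0$, by Theorems \ref{openness} and \ref{area}. It is closed, by the second part of Theorem \ref{compactness}.

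Suppose its largest element $T$ is less than $1$, and consider the components of a corresponding curve. A component whose projection misses $U$ is a $\lambda_t$-curve for every $t$, and we leave it fixed. Any other component is simple, and hence immersed by Theorem \ref{generic}. It therefore continues to slightly larger values of $t$. The union of the components still fills $\Lambda$, and satisfies \eqref{gronwall} by Theorem \ref{area}. This contradicts the choice of $T$.

So there is an $\alpha$-curve of genus at most $g$ which fills $\Lambda$. Its projection is a branched minimal Lagrangian, and Theorem \ref{uniform-ends} gives the stated behaviour at infinity.
\end{proof}

\end{document}
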